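\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\z}{{\mathfrak z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\CP}{\C{\rm P}}
\newcommand{\tr}{{\rm tr}}

\begin{document}
\title{Two-step nilmanifolds with K\"ahler fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which nilmanifolds have the fundamental group of a compact K\"ahler manifold, and answer this question stably for two-step nilmanifolds. We prove that every finitely generated torsion-free two-step nilpotent group has a central power which is the fundamental group of a smooth projective surface. We also determine all the K\"ahler groups among the two-step groups which have a certain product of Heisenberg groups as a central factor.
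\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the realization of nilpotent groups as fundamental groups of compact K\"ahler manifolds. We show that the commutator map of a two-step nilpotent K\"ahler group can be completely arbitrary, provided that it is repeated often enough (see Theorem 1). The same construction gives a necessary and sufficient condition for a two-step nilpotent group to be K\"ahler, once the group is stabilized by Heisenberg groups (see Theorem 2).
\smallskip

A group is {\em K\"ahler} ({\em projective}) if it is the fundamental group of a compact K\"ahler manifold (a smooth complex projective variety). By a {\em two-step group} we mean a finitely generated torsion-free nilpotent group $N$ of class two, that is, the fundamental group of a two-step nilmanifold. Its rational Lie algebra $\n$ is given by the commutator map
$$\omega: \Lambda^2 V \rightarrow \z, \qquad V=H_1(N,\Q), \quad \z=[N,N]\otimes \Q.$$
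Let $C$ be the kernel of $N\rightarrow V$. The $n$-th {\em central power} of $N$ is the two-step group
$$N^{\circ n}=N^n/\{(z_1,\ldots,z_n)\in C^n \mid z_1\cdots z_n=1\}.$$
Its commutator map is $\omega+\cdots+\omega:\Lambda^2(V^n)\rightarrow\z$. For instance, the central powers of the three-dimensional Heisenberg algebra are the Heisenberg algebras $\h_n$ of dimension $2n+1$.
\smallskip

The compact solvmanifolds with K\"ahler structures were determined by Hasegawa \cite{H2, H3}. The proof uses two facts. A polycyclic K\"ahler group is virtually nilpotent (Arapura and Nori \cite{AN}, extended to solvable groups by Delzant \cite{D}), and a K\"ahler nilmanifold is a torus \cite{BG, H1}. For fundamental groups the second fact has no analogue, since non-abelian nilpotent K\"ahler groups exist (Sommese and Van de Ven \cite{SV}, Campana \cite{C}, Carlson and Toledo \cite{CT}). Campana \cite{C} asked which nilpotent groups occur. Carlson and Toledo found strong restrictions, and the Heisenberg case is understood: a lattice of $\h_n$ is K\"ahler exactly when $n\ge 4$ \cite{C, CT}. But the supply of examples has remained small (see the discussion in \cite{R1}), and those known to us have commutator maps of very special kinds. Our first result shows that this is only a matter of multiplicity:
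\medskip

\noindent {\bfseries Theorem 1.} {\em For each $g$ there is an integer $n(g)$ with the following property. If $N$ is any two-step group with $b_1(N)=g$, then $N^{\circ n}$ is the fundamental group of a smooth projective surface for every even $n\ge n(g)$.}
\medskip

Neither ``even'' nor the lower bound can be omitted (see Section 5). As a consequence, {\em every two-step group is a normal subgroup of a projective two-step group with the same commutator subgroup}.
\smallskip

A {\em polarized abelian complex structure} on $\n$ is a complex structure $J$ on $V\otimes\R$ which satisfies $\omega(Jx,Jy)=\omega(x,y)$ and makes the torus $(V\otimes\R)/H_1(N,\Z)$ an abelian variety. Such a $J$ extends to a left-invariant complex structure on the nilmanifold, or on its product with a circle. We write $\h_k^r$ for the direct sum of $r$ copies of $\h_k$. Central factors are defined in Section 2.
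\medskip

\noindent {\bfseries Theorem 2.} {\em For each $r$ there is an integer $k$ with the following property. Let $N$ be a two-step group whose commutator subgroup has rank $r$ and whose Lie algebra $\g$ has $\h_k^r$ as a central factor. Then $N$ is K\"ahler if and only if $\g$ admits a polarized abelian complex structure. In that case $N$ is the fundamental group of a smooth projective surface.}
\medskip

The integer $k$ does not depend on the complementary central factor, which may be of any size.
\smallskip

Our surfaces are Galois closures of branched coverings. Fundamental groups of Galois closures of generic projections to $\CP^2$ were first studied by Moishezon and Teicher \cite{MT}, and Amram, Teicher and Vishne \cite{ATV} found a nilpotent one. Liedtke \cite{L1, L2} described a quotient of such a group as a central extension, and suggested Galois closures as a source of nilpotent groups. The idea that a form with zero trace gives a relation among the $1$-forms of the Galois closure is due to Bastianelli, Pirola and Stoppino \cite{BPS}. We add two things. We bound the whole fundamental group, rather than a quotient of it, by moving the covering in a linear system (Section 3). We also choose the base and the covering so that the kernel of the trace is any prescribed space of skew forms (Sections 4 and 6).
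\smallskip

The results are stable ones, and fall short of a full classification. Our values of $n(g)$ and $k$ are very large, and we do not decide the cases below them. Nor do we treat groups of class three or more; for recent work on the nilpotency class see \cite{CDHP, PR, R2}.

\section{Fundamental results on nilpotent groups and algebraic varieties}

We write a two-step rational Lie algebra $V\oplus\z$ as a triple $(V,\z,\omega)$. We do not require $\omega$ to be onto, and call the triple {\em full} if $\omega$ is onto and $\z\neq0$. The {\em central product} of two triples with the same $\z$ is
$$(U,\z,\omega')\circ(V,\z,\omega)=(U\oplus V,\z,\omega'+\omega),$$
where $U$ and $V$ commute; the two triples are its {\em central factors}. A {\em lattice} of a full triple $\g$ is a two-step group with Lie algebra $\g$. We shall use the following facts.

\begin{list}{}{\topsep=5pt \leftmargin=10pt \itemindent=10pt \itemsep=3pt}
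\item[(1)] Any two lattices of $\g$ are commensurable \cite{Ra}. For a sufficiently divisible $m$, the automorphism $(v,z)\mapsto(mv,m^2z)$ embeds the one in the other with finite index. Hence if one lattice of $\g$ is the fundamental group of a smooth projective surface, then all are.

\item[(2)] Let $X$ be a connected finite complex and $\pi=\pi_1(X)$. The transpose of the commutator map identifies ${\rm Hom}([\pi,\pi]/[\pi,[\pi,\pi]],\Q)$ naturally with the kernel of the cup product $\Lambda^2H^1(X,\Q)\rightarrow H^2(X,\Q)$ (Sullivan \cite{Su}; see also \cite{ABCKT}).

\item[(3)] A solvable K\"ahler group is virtually nilpotent \cite{D}. A linear K\"ahler group is projective (Claudon \cite{Cl}; see also \cite{JL}).

\item[(4)] Let $S$ be a smooth connected locally closed subvariety of a projective space, and $S'$ a general hyperplane section. Then $\pi_1(S')\rightarrow\pi_1(S)$ is onto if $\dim S\ge2$, and bijective if $\dim S\ge 3$ \cite[Part II, Chapters 1 and 5]{GM}.

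\item[(5)] An algebraic family of pairs of varieties is topologically locally trivial over a dense Zariski open subset of its base \cite{V}.

\item[(6)] Let $D$ be a closed subvariety of a smooth connected variety $S$. Then $\pi_1(S\setminus D)\rightarrow\pi_1(S)$ is onto, and its kernel is generated by the {\em meridians} of the components of $D$ of codimension one. All meridians of one component are conjugate.
\end{list}

The following lemma is a form of an argument of Zariski; compare Nori \cite{No} and Shimada \cite{Sh}. Let $\cE\rightarrow T$ be a Zariski locally trivial bundle over a smooth connected variety, whose fiber is a smooth projective variety of dimension at least two. Let $D$ be a reduced divisor on $\cE$. We call $\tau\in T$ {\em good} if $D$ cuts out a reduced divisor $D_\tau$ on the fiber $\cE_\tau$. By (5), the pair $(\cE,D)$ is locally trivial over a dense open subset $T^\circ$. As for any fibration, $\pi_1((\cE\setminus D)|_{T^\circ})$ acts on the group $\pi_1(\cE_\tau\setminus D_\tau)$ of a fiber. This action extends the action of that group on itself by conjugation.
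\medskip

\noindent {\bfseries Lemma 1.} {\em Let $T_1\subset T\setminus T^\circ$ be an irreducible hypersurface whose general point is good. Then the meridians of $\cE|_{T_1}$ act trivially.}

{\em Proof.} Since they are conjugate, it is enough to treat one of them. Write $\cE=T\times S$ near a general point $\tau_1$ of $T_1$, and take a general complete intersection curve $C\subset S$. It meets $D_{\tau_1}$ transversally. By (4) and (5), the map $\pi_1(C\setminus D_\tau)\rightarrow\pi_1(S\setminus D_\tau)$ is onto for general $\tau$. Over a small ball $\Omega$ around $\tau_1$, the space $(\Omega\times C)\setminus D$ is a trivial fibration. Choose $x\in C$ with $\Omega\times\{x\}$ disjoint from $D$. A meridian lying in $\Omega\times\{x\}$ then acts trivially on $\pi_1(C\setminus D_\tau,x)$, and hence on its quotient $\pi_1(S\setminus D_\tau,x)$.
\enskip$\Box$

\section{Galois closures of complete intersections}

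Let $\overline F$ be a normal projective variety of dimension $e$, and $F$ a smooth open subset whose complement is non-empty and of codimension at least four. Let $B$ be a smooth projective surface. Let $L_1,\ldots,L_e$ be line bundles on $\overline F\times B$, each the fifteenth power of a very ample bundle. The exponent guarantees:
\begin{quote}
(J) The $3$-jets of a section of $L_j$ can be prescribed arbitrarily at any four distinct points.
\end{quote}
Let $P$ be the projective space of lines in $\bigoplus_j H^0(L_j)$. For $t\in P$ let $Y_t\subset\overline F\times B$ be the zero scheme of $t$, and $Y_{t,b}$ its fiber over $b\in B$. A point of $Y_{t,b}$ is {\em multiple} if its length exceeds one, a non-isolated point having infinite length. The set
$$R=\{(t,b)\mid Y_{t,b}\not\subset F\}$$
is closed and of codimension at least four, so its image in $P$ has codimension at least two.
\smallskip

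Fix $b$ and $y\in F$. For $1\le l\le4$, the condition on $t$ that $y$ be a point of $Y_{t,b}$ of length at least $l$ has codimension at least $e+l-1$. Indeed, the zeros at which the differential of $t$ along $F$ has corank two or more impose $e+4$ conditions. At a zero of corank one, the scheme is defined by a power series in one variable, whose first $l$ coefficients must vanish. Similarly, the condition that $(y,b)$ be a singular point of $Y_t$ has codimension $e+3$. By (J), conditions at up to four distinct points are independent.

Near a point $y\in F$ of length two, the family of the schemes $Y_{t,b}$ has the form
\begin{equation}\label{fold}
u^2=\varphi(t,b)
\end{equation}
with $\varphi$ holomorphic. The derivative of $\varphi$ in the direction of a section $s$ is non-zero if $s(y,b)$ lies outside the image of the differential of $t$ along $F$. The surface $Y_t$ is smooth at $(y,b)$ exactly when $d_b\varphi\ne0$.

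Let $\Delta\subset P\times B$ be the closure of the set of $(t,b)\notin R$ for which $Y_{t,b}$ has a multiple point. We call a point of $\Delta\setminus R$ {\em simple} if there is only one multiple point, it has length two, and $Y_t$ is smooth there. The triples $(t,b,y)$ with $y\in F$ multiple form an irreducible variety, because the determinant is an irreducible polynomial. Thus $\Delta$ is an irreducible hypersurface, defined by $\varphi=0$ near a simple point.
\medskip

\noindent {\bfseries Lemma 2.} {\em For $t$ outside a subset of $P$ of codimension two, $\Delta_t\subset B$ is a reduced curve, and all but finitely many of its points are simple. For general $t$, $Y_t$ is a smooth surface in $F\times B$, finite over $B$, and $\pi_1(Y_t)=\pi_1(F)\times\pi_1(B)$.}

{\em Proof.} We may disregard the image of $R$. Over a non-simple point there is a point of length at least three, or two multiple points, or a singular point of $Y_t$. For fixed $b$, each of these conditions has codimension at least two in $P$. For fixed $b\neq b'$, the condition that both be non-simple points of $\Delta_t$ therefore has codimension at least four. So the triples $(t,b,b')$ of this kind form a set of dimension at most $\dim P$. If $\Delta_t$ had a curve of non-simple points for all $t$ in a hypersurface, this dimension would be at least $\dim P+1$. Since $d_b\varphi\neq0$ at simple points, the first assertion follows.

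An infinite fiber $Y_{t,b}$ contains two points of length at least three. This has codimension at least four for fixed $b$, and so does not occur for general $t$. The rest follows from Bertini's theorem and (4).
\enskip$\Box$
\medskip

Fix a general $t$, write $Y=Y_t$, and let $d$ be the degree of $Y\rightarrow B$. We define
$$\Gamma=\pi_1(B\setminus\Delta_t)/\langle\text{squares of meridians}\rangle,$$
and call the image of a meridian a {\em reflection}. The reflections generate a normal subgroup $\Gamma_0$, and $\Gamma/\Gamma_0=\pi_1(B)$. The monodromy $\Gamma\rightarrow S_d$ sends reflections to transpositions. A loop with trivial monodromy lifts to a loop on each of the $d$ sheets of $Y$, and the lifts of the square of a meridian are contractible in $Y$. So we obtain homomorphisms
$$p_1,\ldots,p_d:\ker(\Gamma\rightarrow S_d)\rightarrow\pi_1(F).$$
Let $K$ be the intersection of their kernels with $\Gamma_0$. It is a normal subgroup of $\Gamma$.
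\medskip

\noindent {\bfseries Proposition 1.} {\em The subgroup $[K,\Gamma_0]$ is central in $\Gamma$.}

{\em Proof.} Let $\widehat\Gamma$ be the quotient of $\pi_1((P\times B)\setminus\Delta)$ by the squares of the meridians of $\Delta$. We divide the proof into four steps.
\smallskip

\noindent [Step 1] {\em The kernel of $\Gamma\rightarrow\widehat\Gamma$ is central.}

Let $P^\circ\subset P$ be a dense open set over which $(P\times B,\Delta)$ is locally trivial. The action of $\pi_1((P^\circ\times B)\setminus\Delta)$ on $\pi_1(B\setminus\Delta_t)$ permutes the meridians up to inversion, and so descends to $\Gamma$. By Lemmas 1 and 2 it factors through $\pi_1((P\times B)\setminus\Delta)$. A meridian of $\Delta$ is conjugate to one of $\Delta_t$, so its square acts trivially on $\Gamma$. We obtain a homomorphism $\widehat\Gamma\rightarrow{\rm Aut}(\Gamma)$ through which $\Gamma$ acts on itself by conjugation. This proves the assertion.

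It remains to show that each $\kappa\in K$ commutes in $\widehat\Gamma$ with each reflection $\gamma\in\Gamma$. Put $T={\rm Hilb}^2(F)\times B$, and let $T_0\subset T$ be the irreducible divisor of non-reduced subschemes. By (J),
$$\cE=\{(t,\eta,b)\in P\times T\mid \eta\subset Y_{t,b}\}$$
is a projective bundle over $T$. Let $q:\cE\rightarrow P\times B$ be the projection. Let $D\subset\cE$ be the closure of the set where $Y_{t,b}$ has a multiple point in $F$ outside the support of $\eta$. Like $\Delta$, it is an irreducible hypersurface.
\smallskip

\noindent [Step 2] {\em Every point $(\eta,b)$ of $T$ is good for $D$.}

By the counts above, the following hold for $t$ outside a subset of codimension two in the fiber $\cE_{\eta,b}$:
\begin{list}{}{\topsep=3pt \leftmargin=25pt}
\item[(a)] $Y_{t,b}\subset F$;
\item[(b)] the part of $Y_{t,b}$ supported on $\eta$ has length at most three;
\item[(c)] there is at most one multiple point outside $\eta$, and it has length two.
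\end{list}
For (b) with $\eta$ non-reduced, note that one kernel vector of the differential is prescribed. Corank two then costs two further conditions, and so does length four in corank one.

Suppose that such a point $(t,\eta,b)$ lies in $D$. It is a limit of points $(t_i,\eta_i,b_i)$ having a multiple point $y_i$ outside $\eta_i$. By conservation of length and (b), the $y_i$ cannot accumulate on $\eta$. So they converge to the point $y$ of (c), and $D$ is locally defined by the function $\varphi$ of (\ref{fold}) at $y$. By (J) we can change the value of $t$ at $y$ while keeping $\eta$ in the zero scheme. Hence $d\varphi\neq0$ along $\cE_{\eta,b}$. Thus $D$ does not contain the fiber, and meets it transversally outside codimension two, as required.
\smallskip

\noindent [Step 3] {\em Put $\cE'=\cE\setminus(D\cup\cE|_{T_0})$. Then $q$ induces a homomorphism $\pi_1(\cE')\rightarrow\widehat\Gamma$.}

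The sets $R$ and $q^{-1}(R)$ have codimension at least two, and may be discarded. The open subset $\cE^\circ=q^{-1}((P\times B)\setminus\Delta)$ of $\cE'$ is then the covering space of unordered pairs of sheets. Its complement in $\cE'$ is the irreducible hypersurface where one of the two points of $\eta$ is multiple. A general point of this hypersurface lies over a simple point of $\Delta$, and there $q$ is the double covering (\ref{fold}). So its meridian is mapped to the square of a meridian of $\Delta$, and the assertion follows from (6).
\smallskip

\noindent [Step 4] {\em Conclusion.}

Let $\Psi\subset\pi_1(\cE')$ be the image of the fundamental group of a general fiber over $T$. We claim that
$$\Psi=\ker\bigl(\pi_1(\cE')\rightarrow\pi_1(T\setminus T_0)\bigr).$$
Over a dense open set $T^\circ\subset T\setminus T_0$ this is the exact sequence of a fibration. The kernel of $\pi_1(T^\circ)\rightarrow\pi_1(T\setminus T_0)$ is generated by meridians of hypersurfaces $T_1\neq T_0$. Each of them lifts to a meridian of $\cE|_{T_1}$, which is trivial in $\pi_1(\cE')$ because $D$ contains no fiber. This proves the claim. By Step 2 and Lemma 1, every meridian of $\cE|_{T_0}$ centralizes $\Psi$.

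Now let $\gamma$ interchange the sheets $1$ and $2$, and take the pair $\{1,2\}$ as base point of $\cE^\circ$. Then $\gamma$ lifts to a loop $\tilde\gamma$. Near the simple point which $\gamma$ encircles, the pair of colliding sheets is a local inverse of $q$, and it lies over $T_0$ exactly when $\varphi=0$. So $\tilde\gamma$ is a meridian of $\cE|_{T_0}$.

A loop representing $\kappa$ also lifts to a loop $\tilde\kappa$. The space $T\setminus T_0$ is doubly covered by $(F\times F\setminus{\rm diagonal})\times B$, whose fundamental group is $\pi_1(F)^2\times\pi_1(B)$. The image of $\tilde\kappa$ lifts to this covering, and its class there is trivial by the definition of $K$. Hence $\tilde\kappa\in\Psi$, and $\tilde\kappa$ commutes with $\tilde\gamma$. By Step 3, $\kappa$ and $\gamma$ commute in $\widehat\Gamma$.
\enskip$\Box$

\section{Complex structures on two-step nilpotent Lie algebras}

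For any triple $\m=(U,\z,\omega')$, a polarized abelian complex structure is a complex structure $J$ on $U\otimes\R$ preserving $\omega'$, such that $\psi(x,Jy)$ is symmetric and positive definite for some rational skew form $\psi$ on $U$. A lattice in $U$ then defines an abelian variety. For each $\phi\in\z^*$, the form $\omega'_\phi=\phi\circ\omega'$ is a rational divisor class on it. Clearly such structures pass to central products. Both theorems will follow from:
\medskip

\noindent {\bfseries Theorem 3.} {\em For each $g$ there is an even integer $n(g)$ with the following property. Let $\n=(V,\z,\omega)$ be a full triple with $\dim V=g$. Let $\m=(U,\z,\omega')$ be any triple with a polarized abelian complex structure, possibly with $U=0$. Then for every even $n\ge n(g)$, each lattice of $\m\circ\n^{\circ n}$ is the fundamental group of a smooth projective surface.}
\medskip

The triple $\n\circ\n$ always has a polarized abelian complex structure, namely $J(x,y)=(-y,x)$. A basis of $V$ identifies the associated abelian variety with
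$$A=E^g,\qquad E=\C/\Z[\sqrt{-1}],$$
polarized by $\theta=\sum dx_j\wedge dy_j$. The group $\mu$ of fourth roots of unity acts on $A$. The space
$$\cH=H^2(A,\Q)^\mu=H^2(A/\mu,\Q)$$
consists of the rational $(1,1)$-classes, and has dimension $g^2$. For $\phi\in\z^*$, the form
$$c_\phi((x,y),(x',y'))=\phi(\omega(x,x'))+\phi(\omega(y,y'))$$
belongs to $\cH$, and $\phi\mapsto c_\phi$ is injective because $\n$ is full. Since $c_\phi$ has no terms $dx_j\wedge dy_k$, it is annihilated by the linear form
$$\lambda(c)=\int_A c\,\theta^{g-1}.$$

Suppose that $g\ge4$. Put $e=g^2+1$ and
$$\overline F=(A/\mu)\times\CP^{e-g},\qquad F=((A\setminus A[2])/\mu)\times\CP^{e-g},$$
where $A[2]$ is the set of $2$-torsion points. The action of $\mu$ is free outside $A[2]$. So $F$ is smooth, its complement has codimension $g$, and $\pi_1(F)=\Lambda\rtimes\mu$ with $\Lambda=\pi_1(A)$.
\medskip

\noindent {\bfseries Lemma 3.} {\em There are classes $\ell_1,\ldots,\ell_e$ on $\overline F$, each fifteen times a very ample class, such that the linear forms
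$$\lambda_j(c)=\int_{\overline F}c\prod_{i\neq j}\ell_i\qquad(c\in\cH)$$
span $\cH^*$, and $\sum t_j\lambda_j$ is a positive multiple of $\lambda$ for some positive integers $t_j$.}

{\em Proof.} Let $\ell$ be the sum of $\theta$ and the hyperplane class. Let $\delta_1,\ldots,\delta_{e-1}$ be a basis of $\cH$, and put $\delta_e=-(\delta_1+\cdots+\delta_{e-1})$. For small rational $\varepsilon>0$ the classes $\ell_j=\ell+\varepsilon\delta_j$ are ample, and
$$\lambda_j(c)=\lambda_0(c)-\varepsilon\int_{\overline F} c\,\delta_j\,\ell^{e-2}+O(\varepsilon^2),\qquad \lambda_0(c)=\int_{\overline F} c\,\ell^{e-1}.$$
Here $\lambda_0$ is a positive multiple of $\lambda$. The pairing $\int c\,\delta\,\ell^{e-2}$ is a positive multiple of $\int_A c\,\delta\,\theta^{g-2}$, which is non-degenerate on $\cH$ by the Hodge index theorem. The origin is an interior point of the simplex with vertices $\delta_j$. Hence for small $\varepsilon$, $\lambda_0$ is an interior point of the simplex with vertices $\lambda_j$. So the $\lambda_j$ span $\cH^*$, and $\lambda_0$ is a positive rational combination of them. Finally we multiply all the $\ell_j$ by one sufficiently divisible integer.
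\enskip$\Box$
\medskip

We fix such classes and put $d=\int_{\overline F}\ell_1\cdots\ell_e$. Then $d\ge3$, and $d$ depends only on $g$.

\section{Examples}

We illustrate Theorem 3 before proving it.
\medskip

\noindent{\bfseries Example 1.} For $\n=\h_1$, we take $\m=0$ or $\m=\h_1$. We recover the fact that the lattices of $\h_n$ are projective for all large $n$. They are not K\"ahler for $n\le3$ \cite{CT}, so a lower bound on $n$ is needed in Theorem 1.
\medskip

\noindent{\bfseries Example 2.} Let $N$ be the free two-step group on $g$ generators. For $N^{\circ n}$, the space $H_1$ consists of the $n\times g$ matrices, $\z$ consists of the skew $g\times g$ matrices, and
$$[X,Y]={}^tXY-{}^tYX.$$
This group is projective for all large even $n$. If $g$ and $n$ are both odd, then $b_1=gn$ is odd, and the group is not K\"ahler. So the parity condition is needed too.
\medskip

\noindent{\bfseries Example 3.} Let $V$ be a definite quaternion algebra over $\Q$, let $\z={\rm Im}\,V$, and put $\omega(x,y)={\rm Im}(\bar xy)$. Then $\n^{\circ n}$ is a rational form of the quaternionic Heisenberg algebra of dimension $4n+3$. For a non-zero $u\in{\rm Im}\,V$, left multiplication by $u/|u|$ is a polarized abelian complex structure on $\n$, with $\psi(x,y)={\rm Re}(\overline{ux}\,y)$. Taking $\m=0$ or $\m=\n$, we see that the lattices of $\n^{\circ n}$ are projective for all large $n$, even or odd.
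\medskip

\noindent{\bfseries Remark.} The algebra $\n\otimes\C$ can be recovered from $\n^{\circ n}$. Indeed, regard $\omega$ as a family of linear maps $V\rightarrow V^*$ indexed by $\z^*$. By the Krull--Schmidt theorem, its $n$-fold direct sum determines it up to equivalence. Equivalent families of complex skew forms are congruent, by the usual polynomial square root argument. So a list of the two-step K\"ahler groups would contain a list of all rational two-step Lie algebras up to complex isomorphism.

\section{Proof of Theorems 1 and 3}

Theorem 1 is the case $\m=0$ of Theorem 3. For Theorem 3 it is enough to treat $g\ge4$ and $n=2d$, with $\m$ arbitrary. Indeed, any further even number of copies of $\n$ can be absorbed into $\m$, and for $g<4$ we first replace $\n$ by $\n\circ\n$. We keep the notation of Section 4.
\medskip

\noindent (1) {\bfseries \emph{The base and the trace}}
\smallskip

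Let $A'$ be the abelian variety of $\m$, and let $B$ be a smooth complete intersection surface in $S=A'\times(\CP^1)^e$. By the Lefschetz theorem, $\pi_1(B)=\pi_1(A')$, and $H^2(B,\Q)$ contains
$$H^2(S,\Q)=\Lambda^2U^*\oplus\Q h_1\oplus\cdots\oplus\Q h_e,$$
where $h_a$ is the point class of the $a$-th line. Complete the subspace $\{c_\phi\}$ of $\cH$ by a basis $c'_1,\ldots,c'_s$ of a complement; note that $s<e$. Define a linear map $\rho$ from $\cH$ to the rational divisor classes of $S$ by
$$\rho(c_\phi)=-\omega'_\phi,\qquad\rho(c'_a)=h_a.$$
By Lemma 3 we can write $\rho(c)=\sum\lambda_j(c)\nu'_j$ with rational divisor classes $\nu'_j$. Let $\nu$ be a very ample class on $S$; its $h_e$-coefficient is positive. Take $m$ sufficiently divisible, and then $m'$ large. The classes
$$\nu_j=m^2\nu_j'+15\,m't_j\,\nu$$
are then fifteen times very ample classes. We apply Section 3 to line bundles $L_j$ on $\overline F\times B$ of class $\ell_j+\nu_j$, and obtain a finite map $f:Y\rightarrow B$ of degree $d$.

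The class of $Y$ is $\prod(\ell_j+\nu_j)$. So for $c\in\cH$, the {\em trace} $\tr(c)=f_*(c|_Y)\in H^2(B,\Q)$ is
$$\tr(c)=\sum_j\lambda_j(c)\nu_j=m^2\rho(c)+m''\lambda(c)\,\nu$$
for some $m''>0$. If this lies in $\Lambda^2U^*$, the coefficient of $h_e$ shows that $\lambda(c)=0$. The coefficients of $h_1,\ldots,h_s$ then show that $c=c_\phi$ for some $\phi$. As $\lambda(c_\phi)=0$, we have proved
\begin{equation}\label{trace}
\tr^{-1}(\Lambda^2U^*)=\{c_\phi\mid\phi\in\z^*\},\qquad \tr(c_\phi)=-m^2\omega'_\phi.
\end{equation}
\smallskip

\noindent (2) {\bfseries \emph{The surface $X$ and its first cohomology}}
\smallskip

Let $\widehat Y\rightarrow Y$ be the unramified $\mu$-covering induced by $A\rightarrow A/\mu$. By Lemma 2, $\widehat Y$ is connected and $\pi_1(\widehat Y)=\Lambda\times\pi_1(B)$. Label the $4d$ sheets of $\widehat Y\rightarrow B$ by the vectors $\zeta\epsilon_k$, where $\zeta\in\mu$ and $\epsilon_1,\ldots,\epsilon_d$ is the standard basis of $\C^d$. The monodromy maps $\Gamma$ onto a group $W$ of monomial matrices. Let $W_0$ be the image of $\Gamma_0$.

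We claim that, for a suitable labelling, $W_0$ contains the permutation matrices and the diagonal matrices $w_{kl}$ ($k\neq l$) with entry $\sqrt{-1}$ in place $k$, entry $-\sqrt{-1}$ in place $l$, and $1$ elsewhere. Since $\pi_1(\widehat Y)$ maps onto $\Gamma/\Gamma_0=\pi_1(B)$, the group $W_0$ is transitive on the $4d$ sheets. A reflection interchanges some $\epsilon_k$ and $\zeta\epsilon_l$ with $k\neq l$, and fixes the other basis vectors. Choose $d-1$ reflections whose pairs $\{k,l\}$ form a tree. After multiplying the $\epsilon_k$ by elements of $\mu$, they are permutation matrices, and they generate $S_d$. Any other reflection is a transposition $(k\,l)$ times a power of $w_{kl}$. If all these powers were even, $W_0$ would consist of real matrices and would not be transitive. The claim follows.
\smallskip

Let $X'\rightarrow B$ be the normal Galois closure of $\widehat Y\rightarrow B$, with group $W$. Let $X\rightarrow X'$ be a $W$-equivariant resolution. We have the projection $\beta:X\rightarrow B$, and the sheets $\epsilon_k$ give morphisms $a_k:X\rightarrow\widehat Y\rightarrow A$. They induce a $W$-equivariant map
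\begin{equation}\label{H1}
H^1(A,\Q)^d\oplus H^1(B,\Q)\rightarrow H^1(X,\Q).
\end{equation}
This map is injective on each summand. For distinct $k,l,p$, the operator $\frac14(1-w_{kl}^2)(1-w_{kp}^2)$ is the projection onto the $k$-th summand. So the kernel is the sum of its intersections with the summands, and (\ref{H1}) is injective. Equivalently, the homomorphism
$$\alpha:\pi_1(X)\rightarrow\Lambda^d\times\pi_1(B)$$
has image of finite index.
\medskip

\noindent (3) {\bfseries \emph{The fundamental group of $X$}}
\smallskip

Let $\overline\Gamma$ be the group of all lifts of elements of $W$ to the universal covering of $X$. It is an extension of $W$ by $\pi_1(X)$, and by (6) of Section 2 it is a quotient of $\pi_1(B\setminus\Delta_t)$. Over the simple points of $\Delta_t$, the surface $X'$ is smooth and has ramification index two. Hence $\overline\Gamma$ is a quotient of $\Gamma$, and the kernel of $\alpha$ is the image of $K$.

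Since $K\subset\Gamma_0$, Proposition 1 shows that $K$ is nilpotent. So $\pi_1(X)$ is solvable, and by Delzant's theorem it is virtually nilpotent. In particular all its subgroups are finitely generated, and it has a largest finite normal subgroup. Divide $\overline\Gamma$ by this subgroup, and let $\pi$, $\Gamma_0'$ and $K'$ be the images of $\pi_1(X)$, $\Gamma_0$ and $K$. Then $\pi$ has no non-trivial finite normal subgroup. The map $\alpha$ factors through $\pi$, with kernel $K'$.

For $\kappa\in K'$, the map $\gamma\mapsto[\kappa,\gamma]$ is a homomorphism from $\Gamma'_0$ to the center of $\pi$, by Proposition 1. As $\Gamma_0'$ is generated by involutions, the image is finite, and therefore trivial. Thus $K'$ is central in $\Gamma_0'$. In particular $K'$ is abelian, and hence torsion-free.

Put $\pi_0=\pi\cap\Gamma'_0$. It is a normal subgroup of finite index in $\Gamma'_0$, and $[\pi_0,\pi_0]\subset K'\subset\pi_0$. The invariants of $\Gamma_0'$ in $H_1(\pi_0,\Q)$ are isomorphic to $H_1(\Gamma'_0,\Q)$, which is zero. But $\Gamma_0'$ acts trivially on the subgroup $K'/[\pi_0,\pi_0]$ of $H_1(\pi_0,\Z)$. So $[\pi_0,\pi_0]$ has finite index in $K'$.

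Conjugation by $\pi$ is trivial on $\pi_0/K'$, and $K'$ is central in $\pi_0$. Hence $\pi$ centralizes $[\pi_0,\pi_0]$, and so it centralizes the torsion-free group $K'$. We conclude that $\pi$ is torsion-free and nilpotent of class at most two, with $[\pi,\pi]$ of finite index in $K'$. It follows that (\ref{H1}) is an isomorphism.
\medskip

\noindent (4) {\bfseries \emph{The commutator map}}
\smallskip

By (2) of Section 2, the commutator map of $\pi$ is dual to the inclusion of
$${\mathcal C}=\ker\bigl(\Lambda^2H^1(X,\Q)\rightarrow H^2(X,\Q)\bigr).$$
Since $\Gamma_0'$ centralizes $K'$, every element of ${\mathcal C}$ is fixed by $W_0$. We determine the $W_0$-invariants in $\Lambda^2H^1(X,\Q)$ from (\ref{H1}). The matrices $w_{kl}^2$ exclude terms which mix two different summands, because $d\ge3$. The matrices $w_{kl}$ force the component in the $k$-th summand to lie in $\cH$. The permutations force these $d$ components to be equal. So the invariants are the elements
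$$\sum_{k=1}^d a_k^*c+\beta^*\xi,\qquad c\in\cH,\quad \xi\in\Lambda^2U^*.$$
In $H^2(X',\Q)$, the class $\sum a_k^*c$ is the sum of the pull-backs of $c|_Y$ by the $d$ maps $X'\rightarrow Y$ over $B$. It is $W$-invariant, and so comes from $B=X'/W$. Pushing forward to $B$ shows that it is the pull-back of $\tr(c)$. As $\beta^*$ is injective, the above element lies in ${\mathcal C}$ exactly when $\tr(c)+\xi=0$. By (\ref{trace}),
$${\mathcal C}=\Bigl\{\sum_{k=1}^d a_k^*c_\phi+m^2\beta^*\omega'_\phi\Bigm|\phi\in\z^*\Bigr\}.$$
Thus the Lie algebra of $\pi$ is $(U,\z,m^2\omega')\circ(\n\circ\n)^{\circ d}$. After rescaling $U$ by $m$, this is $\m\circ\n^{\circ 2d}$.

Finally, $\pi_1(X)$ has a torsion-free subgroup of finite index, and this subgroup embeds in $\pi$ with finite index. The corresponding covering of $X$ is a smooth projective surface whose fundamental group is a lattice of $\m\circ\n^{\circ 2d}$. By (1) of Section 2, every lattice is realized. Theorems 1 and 3 are proved.
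\hfill$\Box$

\section{Nilmanifolds with K\"ahler fundamental groups}

We now prove Theorem 2, with $k=n(2r)$. Write $\g=(V,\z,\omega)$. The factor $\h_k^r$ gives a basis $z_1,\ldots,z_r$ of $\z$ and subspaces $V_1,\ldots,V_r$ of $V$ of dimension $2k$. Here $\omega(V_a,V)=\Q z_a$, and $\omega$ is non-degenerate on $V_a$.
\smallskip

Suppose that $N$ is K\"ahler. It is linear, so by (3) of Section 2 it is the fundamental group of a smooth projective variety. The Albanese variety gives a polarizable complex structure $J$ on $V\otimes\R$. The kernel of the cup product is a Hodge substructure. So by (2) of Section 2, the circle $\{e^{sJ}\}$ acts by automorphisms of $\g\otimes\R$. We must show that it acts trivially on $\z\otimes\R$.

Call a line $l\subset\z\otimes\R$ {\em special} if there are $x,y\in V\otimes\R$ with $\omega(x,y)\neq0$ such that $\omega(x,V)$ and $\omega(y,V)$ lie in $l$. Pairs belonging to different special lines commute with each other, and so are linearly independent. Hence there are only finitely many special lines. The circle is connected, so it preserves each of them. It is also compact, so it fixes them pointwise. The lines $\R z_a$ are special and span $\z\otimes\R$. Thus $J$ is a polarized abelian complex structure.
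\smallskip

Conversely, let $J$ be a polarized abelian complex structure, with polarization $\psi$. The rational subspace
$$R_a=\{x\in V\mid\omega(x,V)\subset\Q z_a\}$$
contains $V_a$. It is $J$-invariant, and so is the radical of $\omega|_{R_a}$. Let $S_a$ be the $\psi$-orthogonal complement of this radical in $R_a$. Then $S_a$ is rational and $J$-invariant, $\omega$ is non-degenerate on it, and $\dim S_a=2k_a\ge2k$. The $S_a$ commute with each other. Put
$$U=\{x\in V\mid \omega(x,S_a)=0\text{ for all }a\}.$$
Then $V=U\oplus S_1\oplus\cdots\oplus S_r$, and $U$ is $J$-invariant. So $(U,\z,\omega|_U)$ inherits a polarized abelian complex structure.

Split each $S_a$ into two orthogonal symplectic spaces, of dimensions $2k$ and $2(k_a-k)$. Give the second its standard polarized complex structure, and add it to $U$. We obtain
$$\g=\m\circ(\h_1^r)^{\circ k},$$
where $\m$ has a polarized abelian complex structure. By Theorem 3, $N$ is the fundamental group of a smooth projective surface.
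\hfill$\Box$
\medskip

\noindent{\bfseries Example 4.} The condition of Theorem 2 is stronger than the evenness of $b_1$. Let $\m=(U,\Lambda^2U,{\rm id})$ be the free two-step algebra on four generators, so that $r=6$, and let $\g=\m\circ\h_k^6$. Here $R_a=V_a$. So an abelian complex structure $J$ would preserve each $V_a$, and hence $U\otimes\R$. But the only endomorphisms of $U\otimes\R$ which preserve all skew forms are $\pm1$. Thus no lattice of $\g$ is K\"ahler, whereas by Theorem 2 every lattice of $\m\circ\g$ is projective.

\end{document}
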